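\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sP}{\mathscr P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sJ}{\mathscr J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathscr End}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\SW}{\mathrm{SW}}
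\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Factorization of wildly ramified sheaves]{Factorization of wildly ramified \'etale sheaves with small Swan divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a wildly ramified $\ell$-adic sheaf with simple adjoint monodromy group $\mathbf G$, on the complement of a simple normal crossing divisor in a smooth projective variety of characteristic $p$, is generically a pull-back from a variety of dimension at most the rank of $\mathbf G$. We assume that the rank and the Swan conductors of the sheaf are less than $p$ and that its local monodromy groups have normal $p$-Sylow subgroups. In rank $2$, we replace the last assumption by a bound on the self-intersection of the Swan divisor. As an application, such rank $2$ sheaves over finite fields are of geometric origin.
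\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Abbes and Saito's logarithmic ramification theory attaches a Swan divisor to an \'etale sheaf on a smooth variety $X$ of characteristic $p>0$ (\cite{as1}). Following Deligne's program, Hu proved that this divisor can be computed on curves, and that it bounds the ramification of the pull-backs of the sheaf (\cite{hu}). These results concern maps {\it to} $X$. Our subject is the opposite direction: wild ramification can force the sheaf to descend along a map {\it from} $X$.

In complex geometry, statements of this kind are called factorization theorems. By Zuo and Katzarkov, a non-rigid Zariski dense representation of the fundamental group of a projective manifold in a simple group comes, after a generically finite covering, from a variety whose dimension is at most the rank of the group (\cite{zuo,katz}). Corlette and Simpson classified representations of rank $2$ (\cite{cs}). Loray, Pereira and Touzet found that irregular singularities have the same effect as non-rigidity: an irregular flat connection of rank $2$ is virtually abelian or comes projectively from a curve (\cite[Theorem E]{lpt}). Since wild ramification is the analogue of irregularity, one may ask for a factorization theorem for wildly ramified sheaves. We prove one in every rank and dimension.

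\subsection{}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $\Lambda$ a finite extension of $\bF_\ell$ or of $\bQ_\ell$, where $\ell\neq p$. Let $X$ be a connected smooth projective $k$-scheme of dimension $n$, $K$ its function field, $D$ a divisor with simple normal crossing on $X$, and $U=X-D$. Let $\sF$ be a lisse sheaf of $\Lambda$-modules of rank $r$ on $U$, $\rho:\pi_1(U)\to\mathrm{GL}_r(\Lambda)$ its monodromy representation and $\Gamma$ the image of $\rho$. The Swan divisor is
\begin{equation*}
\SW_X(\sF)=\sum_i\sw_{D_i}(\sF)\cdot D_i,
\end{equation*}
where $D_i$ runs through the components of $D$. We denote by $\Gamma^w$ the closed normal subgroup of $\Gamma$ generated by the images of the wild inertia groups at the generic points of $D$. It is trivial if and only if $\SW_X(\sF)=0$.

\subsection{}\label{nps}
For a closed point $x$ of $X$, let $U_x$ be the inverse image of $U$ in the henselization of $X$ at $x$, and $I_x\subseteq\Gamma$ the image of $\pi_1(U_x)$. We say that $\sF$ satisfies (NpS) at $x$ if $I_x$ has a normal $p$-Sylow subgroup $P_x$, and that it satisfies (NpS) if it does so at every $x$. This condition comes from Abbes and Saito (\cite[1.5 and \S2]{rc}). The group $P_x$ is finite, and it is abelian if $r<p$.

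For a subfield $k\subseteq K_0\subseteq K$ algebraically closed in $K$, we denote by $\Delta(K_0)$ the kernel of the surjection of absolute Galois groups $G_K\to G_{K_0}$. We say that $\sF$ {\it comes from dimension} $\leq m$ if $\rho$ is trivial on $\Delta(K_0)$ for some $K_0$ of transcendence degree $\leq m$ over $k$. This means that, on a dense open subset of $U$, the sheaf $\sF$ is the pull-back of a lisse sheaf on a variety of dimension $\leq m$.

Our main result is the following.

\begin{theorem}\label{main}
Assume that $r<p$, that all coefficients of $\SW_X(\sF)$ are less than $p$, and that $\sF$ satisfies {\rm(NpS)}. Let $m$ be the largest rank of the groups $P_x$. Then there exists a subfield $K_0$, algebraically closed in $K$ and of transcendence degree $\leq m$ over $k$, such that $\rho(\Delta(K_0))$ centralizes $\Gamma^w$.
\end{theorem}

\begin{corollary}\label{simple}
We keep the assumptions of Theorem \ref{main} and assume that $\SW_X(\sF)\neq0$.
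\begin{itemize}
\item[(1)] If $\Lambda$ has characteristic $0$ and the Zariski closure of $\Gamma$ is a connected simple group $\mathbf G$ of adjoint type, then $\sF$ comes from dimension $\leq\mathrm{rank}\,\mathbf G$.
\item[(2)] If $\Gamma$ is a finite non-abelian simple group of $p$-rank $m$, then $\sF$ comes from dimension $\leq m$.
\end{itemize}
\end{corollary}

\subsection{}
The bound on $p$ in Theorem \ref{main} does not depend on the geometry of $(X,D)$. One can achieve (NpS) by blowing up (\cite[\S2]{rc}), but the new Swan conductors may exceed $p$. When $\Gamma$ has cyclic $p$-Sylow subgroups, we control this process and obtain a statement with only numerical conditions on the ramification. We have not obtained such a statement for groups of higher $p$-rank.

\begin{theorem}\label{cyclic}
Assume that $n\geq2$ and $r<p$, and that $\Gamma$ has cyclic $p$-Sylow subgroups and no non-trivial normal $p$-subgroup. Put $R=\SW_X(\sF)$. Assume that, for some very ample divisor $H$,
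\begin{equation}\label{numerical}
\text{all coefficients of $R$ are less than $p$}\quad\text{and}\quad R^2\cdot H^{n-2}<p.
\end{equation}
Then the conclusion of Theorem \ref{main} holds with $m=1$.
\end{theorem}

\begin{corollary}\label{ranktwo}
Assume that $n\geq 2$, $p\geq5$, $r=2$ and that $\Gamma$ is not solvable. Assume that $R=\SW_X(\End(\sF))$ is non-zero and satisfies \eqref{numerical}. Then:
\begin{itemize}
\item[(1)] The sheaf $\End(\sF)$ comes from a curve.
\item[(2)] If $k=\ol\bF_p$ and $\sF$ is the pull-back of an $\ell$-adic sheaf with determinant of finite order on a model of $U$ over a finite field, then $\sF$ is of geometric origin on a dense open subset.
\end{itemize}
\end{corollary}

For $U=\bA^n_k$, condition \eqref{numerical} says that the Swan conductor at infinity is less than $\sqrt p$. Part (2) is a case of a question of Drinfeld (\cite{dr}).

\subsection{}
The proof of Theorem \ref{main} has three steps. A character of order $p$ is given by an equation $y^p-y=f$, and the polar part of $f$ is not well defined in general. We first show that it becomes canonical when the Swan conductors are less than $p$. There are at most $m$ independent polar parts at each point. It follows that the functions which are regular wherever the polar parts vanish generate a field of transcendence degree $\leq m$. This gives $K_0$.

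Next, we multiply all polar parts by $1+\ve$ and obtain a deformation of the coverings attached to $\sF$ over a curve $T$. The model for this construction is the variation of the additive character in an exponential sum.

Finally, we exchange the two factors and view the deformation as a family of coverings of $T$ parametrized by $U$. We prove that the generic member of such a family is defined over the algebraic closure of the field generated by the regular functions on the parameter space. Hence $\Delta(K_0)$ commutes with the monodromy along $T$, which contains the wild inertia groups.

\subsection{}
The closest earlier result is \cite[Theorem E]{lpt}, of which Corollary \ref{ranktwo}~(1) is an $\ell$-adic counterpart. Our method is different from the complex ones, but several of its ingredients have predecessors. Deforming wild coverings of curves by changing local Artin--Schreier equations and patching is a standard technique (\cite{bm,pries}). Proposition \ref{moduli} is close in spirit to Harbater's theorem that coverings of an affine curve with a $p$-group as Galois group have ind-affine moduli (\cite{har}), and to Deligne and Laumon's theorem on families with constant Swan conductor (\cite{lau}). Its proof uses the different of log surface theory (\cite[Chapters 2--4]{kollar}). The blow-up argument of \S8 relies on Hu's pull-back inequality, and is inspired by Kedlaya's numerical approach to turning points (\cite{ked}).

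\subsection{}
After fixing the notation in \S2, we collect facts on Swan conductors in \S3. Polar parts are constructed in \S4 and rescaled in \S5. Families of coverings of a curve are studied in \S6. We prove Theorem \ref{main} in \S7, and Theorem \ref{cyclic} and its application in \S8.

\section{Notation}

\subsection{}
We keep the notation of \ref{setup} and \ref{nps}. A variety is an integral separated scheme of finite type over an algebraically closed field. We put $\wp(f)=f^p-f$. For an $\bF_p$-vector space $P$ and an $\bF_p$-algebra $A$, the operator $\wp$ acts on $P\otimes_{\bF_p}A$ through the second factor. The {\it coordinates} of $\varphi\in P\otimes A$ are the elements $\chi(\varphi)\in A$, where $\chi$ is a linear form on $P$.

\subsection{}\label{level}
If $\Lambda$ is finite, let $M$ be the stalk of $\sF$. Otherwise, let $M$ be the reduction of a $\Gamma$-stable lattice in the stalk. In both cases we extend the scalars of $M$ to $\ol\bF_\ell$. The kernel of the action of $\Gamma$ on $M$ is a pro-$\ell$ group. A {\it level} is a quotient $G$ of $\Gamma$ by an open normal subgroup contained in this kernel. Given a level, we denote by $V\to U$ the corresponding connected $G$-torsor and by $\pi:Y\to X$ the normalization of $X$ in $V$.

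The $p$-subgroups of $G$ act faithfully on $M$, so they are abelian if $r<p$. The sheaf defined by $M$ has the same Swan divisor as $\sF$. Condition (NpS) holds at $x$ if and only if the image of $I_x$ in every level has a normal $p$-Sylow subgroup.

\section{Swan conductors}

\subsection{}\label{kato}
Let $L$ be the fraction field of the strict henselization of a smooth $k$-variety at the generic point of a divisor, and $t$ a uniformizer. For $e$ prime to $p$, we put $L_e=L(t^{1/e})$. The union $L^{\mathrm t}$ of the $L_e$ is the maximal tame extension of $L$. Passing from $L$ to $L_e$ multiplies logarithmic slopes by $e$ (\cite[Proposition 3.15]{as1}). Swan conductors of representations of $G_L$ are integers (\cite{xiao}).

Let $\chi$ be a character of $G_L$ of $p$-power order. Its Swan conductor equals the one defined by Kato with Witt vectors (\cite{kato}, \cite[\S9]{mla}). We use the following consequences:
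\begin{itemize}
\item[(i)] If $\chi^p=1$, then $\sw(\chi)$ is the smallest pole order of an element of $L$ representing $\chi$ in $L/\wp L$.
\item[(ii)] We have $\sw(\chi)\geq p\cdot\sw(\chi^p)$, and $\sw(\chi)=0$ only if $\chi=1$.
\end{itemize}

\subsection{}
We call an element of $L^{\mathrm t}$ {\it small} if it is a finite sum of elements $f_i\in L_{e_i}$ with $\ord_{L_{e_i}}(f_i)>-p$. Small elements form an $\bF_p$-vector space stable under the Galois group.

\begin{lemma}\label{small}
If $f\in L_e$ is small and not integral, then $\ord_{L_e}(f)$ is prime to $p$. In particular, a small element of $\wp L^{\mathrm t}$ is integral.
\end{lemma}
\begin{proof}
Identify the completion of $L$ with a field $F((t))$. The negative exponents of $t$ in the expansion of a small element have the form $-a/e_i$ with $0<a<p$, so they are $p$-adic units. On the other hand, a non-integral element $\wp(g)$ has order $p\cdot\ord(g)$.
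\end{proof}

\begin{theorem}[{\cite[Theorem 6.6]{hu}}]\label{hu}
Let $h:X'\to X$ be a morphism of smooth $k$-schemes such that $X'\times_XD$ is a Cartier divisor. Then $\SW_{X'}(h^*\sF)\leq h^*\SW_X(\sF)$.
\end{theorem}

\section{Polar parts}

\subsection{}\label{local}
In this section, we assume that $r<p$ and that all coefficients of $\SW_X(\sF)$ are less than $p$. We fix a level $G$.

Let $x$ be a closed point of $X$ such that the image $I\subseteq G$ of $I_x$ has a normal $p$-Sylow subgroup $P$. Let $A$ be the henselization of $\sO_{X,x}$, let $t_1,\dots,t_b$ be equations of the branches of $D$ at $x$, and put $t=t_1\cdots t_b$. By Abhyankar's lemma, there is an integer $e$ prime to $p$ such that $\pi_1(U_x)\to I/P$ factors through the Galois group $\mu=\mu_e^b$ of the Kummer covering
\begin{equation*}
U'=\Spec(A'[1/t]),\qquad A'=A[t_1^{1/e},\dots,t_b^{1/e}].
\end{equation*}
We obtain a surjection $a:\pi_1(U')\to P$. Since $P$ is abelian, $\mu$ acts on it by conjugation, and $a\in H^1(U',P)$ is $\mu$-invariant.

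\begin{proposition}\label{polar}
The group $P$ is killed by $p$. The class $a$ is represented by a $\mu$-invariant element $\varphi\in P\otimes A'[1/t]$ whose coordinates are small along every branch of $D$.
\end{proposition}
\begin{proof}
Let $\chi$ be a character of $P$ occurring in $M$, and $\mu_\chi\subseteq\mu$ its stabilizer. Let $e_j$ be the cardinality of its orbit under the $j$-th factor of $\mu$. Let $L$ be the local field of the $j$-th branch, and $s_j$ the Swan conductor of $\chi\circ a$ over $L_e$. The conjugates of $\chi$ give a subspace of $M$ of dimension $\geq e_j$ and of logarithmic slope $s_j/e$. Hence
\begin{equation}\label{sj}
e_js_j/e<p.
\end{equation}
The character $\chi\circ a$ is invariant under $\mathrm{Gal}(L_e/L_{e_j})$, whose order is prime to $p$. So it extends to a character of $G_{L_{e_j}}$ of $p$-power order, with Swan conductor $e_js_j/e$. By \ref{kato}~(ii), $\chi^p\circ a$ is unramified along every branch. By purity, it is trivial. The characters occurring in $M$ generate the dual of $P$, so $P$ is killed by $p$.

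We now view $\chi$ as a linear form, and we put $\tau_j=t_j^{1/e}$. Let $f\in A'[1/t]$ represent $\chi\circ a$, with pole order $m_j\geq s_j$ along $\tau_j=0$. Suppose that $m_j>s_j$ for some $j$. By \ref{kato}~(i), $p$ divides $m_j$ and the residue of $\tau_j^{m_j}f$ is the $p$-th power of an element $w$ of the fraction field of $A'/(\tau_j)$. This element has poles only along the other $\tau_i$, of order at most $m_i/p$. So it lifts to
\begin{equation*}
\wt w\in\prod_{i\neq j}\tau_i^{-\lfloor m_i/p\rfloor}\cdot A'.
\end{equation*}
Subtracting $\wp(\wt w\tau_j^{-m_j/p})$ from $f$ lowers $m_j$ and raises no other $m_i$. Hence we may assume that $m_j=s_j$ for all $j$.

After averaging, we may also assume that $f$ is $\mu_\chi$-invariant. Along the $j$-th branch, $f$ then lies in $L_{e_j}$, and it is small by \eqref{sj}. Letting $\chi$ run through a basis of the dual of $P$, we get a representative of $a$ with small coordinates. We average it over $\mu$.
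\end{proof}

\subsection{}\label{generic}
At a general closed point of a component of $D$, the group $I$ is the inertia group at the generic point. So Proposition \ref{polar} applies there without assuming (NpS). By Lemma \ref{small}, a non-trivial character of $P$ is given over $L_e$ by an equation $\wp(y)=f$, where the pole order $s$ of $f$ is prime to $p$. Its logarithmic slope over $L$ is $s/e$. In particular, the Swan conductor of $\sF$ does not change upon restriction to a smooth curve transversal to $D$ at a general point.

\subsection{}\label{chart}
We return to \ref{local}. As $I$ normalizes $P$, the group $P$ defines a subsheaf $\sP$ of the sheaf $\Aut_G(V)$ of automorphisms of the torsor $V$ over $U_x$. It is a locally constant sheaf of $\bF_p$-vector spaces, constant on $U'$, and $\varphi$ is a section of $\sP\otimes\sO$ over $U_x$. On $U'$, the torsor $V$ is induced from the $P$-torsor $\wp(y)=\varphi$.

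All these data spread out to an \'etale neighborhood $X_\alpha$ of $x$. We shrink it so that every component of the inverse image of $D$ passes through $x$. We call the resulting triple $(X_\alpha,\sP_\alpha,\varphi_\alpha)$ a {\it chart}, and we put $U_\alpha=X_\alpha\times_XU$. A section of $\sP_\alpha\otimes\sO$ is called {\it integral} if its coordinates are regular on the Kummer covering. By normality, this can be checked at the generic points of $D$.

\begin{lemma}\label{compare}
Let $x$ be a closed point of the fiber product $X_\alpha\times_XX_\beta$ of two charts. Over $U_x$, there is a section $\psi$ of $(\sP_\alpha\cap\sP_\beta)\otimes\sO$ such that $\varphi_\alpha-\psi$ and $\varphi_\beta-\psi$ are integral.
\end{lemma}
\begin{proof}
The monodromy of $\sP_\alpha$ on $U_x$ has order prime to $p$, so there is a projector from $\sP_\alpha$ onto $\sP_\alpha\cap\sP_\beta$. Let $\psi$ be the image of $\varphi_\alpha$. Let $L$ be the local field of a branch through $x$, and choose a point of $V$ over a separable closure of $L$. It identifies the stalks of $\sP_\alpha$ and $\sP_\beta$ with subgroups of $G$. Both contain the image of the homomorphism $G_{L^{\mathrm t}}\to G$ defined by $V$. The sections $\varphi_\alpha$, $\varphi_\beta$ and $\psi$ all represent this homomorphism and have small coordinates. We conclude by Lemma \ref{small}.
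\end{proof}

\subsection{}\label{W}
From now until the end of \S5, we assume (NpS), so that the charts cover $X$. The pull-back of $\Aut_G(V)$ to $V$ is the constant group $G$. Hence, on a connected component of $Y\times_XX_\alpha$, the sheaf $\sP_\alpha$ becomes a subgroup of $G$ of rank $\leq m$, and the coordinates of $\varphi_\alpha$ become rational functions. By Lemma \ref{compare}, the module generated by $1$ and these coordinates does not depend on the chart. We obtain a $G$-stable coherent fractional ideal $\sJ\supseteq\sO_Y$, equal to $\sO_Y$ on $V$.

Let $Y'$ be the normalized blow-up of $\sJ$. We have $\sJ\sO_{Y'}=\sO_{Y'}(Z)$ for an effective Cartier divisor $Z$. We denote by $W$ the smooth locus of $Y'-Z$. It contains $V$.

\begin{proposition}\label{trdeg}
The ring $\sO(W)$ has transcendence degree $\leq m$ over $k$.
\end{proposition}
\begin{proof}
Let $E$ be an irreducible component of $Z$ with its reduced structure. The line bundle $\sO(Z)$ is generated by $1$ and the coordinates of $\varphi_\alpha$, and its section $1$ vanishes on $E$. So the restriction $\ol\varphi_\alpha$ of $\varphi_\alpha$ to $E$ vanishes nowhere.

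At a point of the chart above the generic point of $E$, let $Q\subseteq G$ be the smallest subgroup of $\sP_\alpha$ such that $\ol\varphi_\alpha$ lies in $Q\otimes\sO(Z)|_E$. Integral sections restrict to zero on $E$. Hence, by Lemma \ref{compare}, $Q$ and $\ol\varphi_\alpha$ depend neither on the chart nor on this point. We obtain a nowhere vanishing global section of $Q\otimes\sO(Z)|_E$. Since $Q$ has rank $\leq m$, the bundle $\sO(Z)|_E$ is the pull-back of $\sO(1)$ by a morphism $E\to\bP^{m-1}$.

The sheaf $\sO_Z$ has a finite filtration whose quotients are coherent sheaves on the components $E$. Hence $h^0(Z,\sO(jZ)|_Z)=O(j^{m-1})$, and $h^0(Y',\sO(jZ))=O(j^m)$. Since $Y'$ is normal, $\sO(W)$ is the union of the spaces $H^0(Y',\sO(jZ))$. So it cannot contain $m+1$ algebraically independent elements.
\end{proof}

\subsection{}\label{Kzero}
The ring $\sO(W)$ is integral over $\sO(W)^G\subseteq\sO(U)$. We define $K_0$ to be the algebraic closure in $K$ of the fraction field of $\sO(W)^G$.

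This field does not depend on the level. Indeed, a chart for a higher level induces a chart for $G$ with the same coordinates. So the fractional ideal at the higher level is generated by $\sJ$, and $Y'-Z$ is replaced by a finite covering.

\section{Rescaling the polar parts}

\subsection{}
We keep the notation of \ref{W}, and we denote by $G^w$ the image of $\Gamma^w$ in $G$. Let $k'$ be an algebraic closure of $k((\ve))$.

\begin{proposition}\label{formal}
There exists a $G$-torsor $\cV$ on $U\times_k\Spec(k[[\ve]])$, with special fiber $V$, such that:
\begin{itemize}
\item[(i)] Its pull-back to $V_{k[[\ve]]}$ extends to a $G$-torsor on $W_{k[[\ve]]}$.
\item[(ii)] If $N$ is a normal subgroup of $G$ which does not contain $G^w$, then $\cV/N$ and $V/N$ are not isomorphic over $U_{k'}$.
\end{itemize}
\end{proposition}
\begin{proof}
For a chart $\alpha$, let $\mathcal T_\alpha$ be the $\sP_\alpha$-torsor on $U_\alpha\times\Spec(k[\ve])$ defined by
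\begin{equation*}
\wp(y)=\ve\varphi_\alpha.
\end{equation*}
Since $\sP_\alpha$ acts on $V$ by automorphisms of $G$-torsors, we can twist $V$ by $\mathcal T_\alpha$. Let $\cV_\alpha$ be the resulting $G$-torsor and $\sA_\alpha$ the integral closure of $\sO_{X_\alpha}[\ve]$ in it.

The section $y=0$ of $\mathcal T_\alpha$ along $\ve=0$ extends uniquely modulo $\ve^j$ for each $j\geq1$. It identifies $\cV_\alpha$ modulo $\ve^j$ with the constant torsor. Since $\sA_\alpha$ is normal, the associated points of $\sA_\alpha/\ve^j$ lie over the generic points of $X_\alpha$. Hence $\sA_\alpha/\ve^j$ is identified with a subalgebra of the direct image on $X_\alpha$ of $\sO_V[\ve]/\ve^j$.

We claim that this subalgebra does not depend on the chart. We take $x$ and $\psi$ as in Lemma \ref{compare} and work over the henselization of $X\times\bA^1$ at $(x,0)$. By Hensel's lemma, the equation $\wp(y)=\ve(\varphi_\alpha-\psi)$ has a unique solution on the Kummer covering which vanishes along $\ve=0$. By uniqueness, it descends. Hence $\cV_\alpha$ is isomorphic to the twist of $V$ by the torsor $\wp(y)=\ve\psi$, by an isomorphism which is the identity along $\ve=0$. The same holds for $\cV_\beta$. This proves the claim.

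By \'etale descent, we get a compatible system of coherent $\sO_X[\ve]/\ve^j$-algebras with $G$-action. Since $X$ is projective, Grothendieck's existence theorem gives a coherent algebra $\sA$ with $G$-action on $X_{k[[\ve]]}$. For a closed point $x$ of $X_\alpha$, the algebras $\sA$ and $\sA_\alpha$ have the same base change to $\widehat\sO_{X,x}[[\ve]]$. The spectra of these rings are flat over $X_{k[[\ve]]}$, and their images cover it by properness. So the restriction $\cV$ of $\Spec(\sA)$ to $U_{k[[\ve]]}$ is a $G$-torsor.

(i) Let $w$ be a closed point of $W$. The torsor $V$ is trivial over itself, and the coordinates of $\varphi_\alpha$ are regular at $w$. Hence $\cV$ is trivial on the inverse image of $U$ in $\Spec(\widehat\sO_{W,w}[[\ve]])$. It is therefore unramified along $E_{k[[\ve]]}$, for each prime divisor $E\subseteq W-V$. We conclude by purity.

(ii) Choose a component of $D$ whose wild inertia group $P$ is not contained in $N$, and a chart $\alpha$ at a general point of it (\ref{generic}). Let $\chi$ be a non-zero linear form on $P$ which is trivial on $P\cap N$. On the Kummer covering, $\cV_\alpha$ is induced from the $P$-torsor $\wp(y)=(1+\ve)\varphi_\alpha$, and $\chi(\varphi_\alpha)$ has a pole of order $s$ prime to $p$. Restrict it to an arc $\Spec(k[[z]])$ of the Kummer covering, transversal to the boundary at a general point. We get a series $f=cz^{-s}+\cdots$ with $c\in k^\times$.

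The splitting field of $\cV/N$ over $k'((z))$ contains a root of $\wp(y)=(1+\ve)f$. All subextensions of the splitting field of $V/N$ are defined over $k((z))$. So, if the two torsors were isomorphic, $(1+\ve)f$ would be congruent modulo $\wp$ to a polynomial in $z^{-1}$ with coefficients in $k$ and exponents prime to $p$. Comparing the leading terms gives $(1+\ve)c\in k$, which is absurd.
\end{proof}

\begin{proposition}\label{family}
There exist a connected smooth $k$-curve $T$, a point $t_0\in T(k)$ and a $G$-torsor $\cV$ on $U\times T$ with $\cV_{t_0}=V$, such that:
\begin{itemize}
\item[(i)] The pull-back of $\cV$ to $V\times T$ extends to a $G$-torsor on $W\times T$.
\item[(ii)] A normal subgroup $N$ of $G$ such that $\cV/N\cong(V/N)\times T$ contains $G^w$.
\end{itemize}
\end{proposition}
\begin{proof}
If $G^w=1$, we take a constant family. Assume that $G^w\neq1$. The torsor of Proposition \ref{formal} and its extension over $W$ are defined over a finitely generated $k$-subalgebra of $k[[\ve]]$. Let $T_1$ be the spectrum of this subalgebra and $t_0\in T_1(k)$ the point $\ve=0$.

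Let $N$ be a normal subgroup not containing $G^w$. The scheme of isomorphisms from $V/N$ to $\cV/N$ is finite \'etale over $U\times T_1$. Its geometric generic fiber over $T_1$ has no component of degree $1$ over $U$. By constructibility, the same holds for its fibers over a dense open subset of $T_1$. Choose a closed point $t_1$ which lies in these open subsets for all $N$. We take for $T$ the normalization of an integral curve through $t_0$ and $t_1$, and we lift $t_0$ to $T$.
\end{proof}

\section{Families of coverings of a curve}

\subsection{}\label{diff}
This section is independent of the preceding ones. We first recall the different. Let $S$ be a normal surface over $k$, or a normal flat proper curve over an excellent discrete valuation ring, and $K_S$ its canonical divisor relative to the base. Let $B$ be a reduced divisor on $S$ such that $K_S+B$ is $\bQ$-Cartier, and $E^\nu$ the normalization of a component $E$ of $B$. Let $h:S'\to S$ be the minimal resolution. We denote strict transforms by a prime and write
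\begin{equation*}
h^*(K_S+B)=K_{S'}+B'+A.
\end{equation*}
The adjunction formula on $S'$ gives
\begin{equation}\label{adj}
(K_S+B)|_{E^\nu}=K_{E^\nu}+\sum_{\beta\in E^\nu}\delta_\beta\cdot\beta,
\end{equation}
where $\sum\delta_\beta\cdot\beta$ is the sum of the conductor of $E^\nu\to E'$ and the pull-back of $B'-E'+A$.

\begin{lemma}\label{different}
Let $\beta$ be a closed point of $E^\nu$ and $y$ its image in $S$.
\begin{itemize}
\item[(i)] We have $\delta_\beta\geq0$. If $\delta_\beta=0$, then $S$ is regular at $y$.
\item[(ii)] Assume that $S$ is a surface over $k$. If another component of $B$ passes through $y$, then $\delta_\beta\geq1$. If two other components do, then $\delta_\beta>1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For an exceptional curve $F$, we have $K_{S'}\cdot F\geq0$. Hence $A\cdot F\leq0$, with strict inequality if $F$ meets $B'$. By the negativity of the exceptional intersection matrix, $A$ is effective, and its support contains $h^{-1}(y)$ if $y$ is singular.

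(ii) We use Mumford's pull-back of Weil divisors, so that no $\bQ$-Cartier assumption is needed. Adding a component to $B$ adds its pull-back to $B'+A$. This does not decrease $\delta_\beta$, and increases it if the component passes through $y$. So it suffices to show that $\delta_\beta\geq1$ when $B=E+C$ with $y\in C$.

This is clear if $y$ is regular. Otherwise, choose a reduced chain $F_0$ of exceptional curves joining the image of $\beta$ to $C'$. For each exceptional curve $F$, we have $(K_{S'}+B'+F_0)\cdot F\geq0$. Indeed, if $F$ belongs to the chain, then $(K_{S'}+F)\cdot F\geq-2$ and $(B'+F_0-F)\cdot F\geq2$. By negativity again, $A\geq F_0$.
\end{proof}

\begin{proposition}\label{moduli}
Let $W$ be a normal $k$-variety, $\Omega$ an algebraic closure of $k(W)$, and $k_0$ the algebraic closure in $\Omega$ of the fraction field of $\sO(W)$. Let $T$ be a connected smooth $k$-curve, $G$ a finite group and $\cV$ a $G$-torsor on $W\times T$. Then the pull-back of $\cV$ to $T_\Omega$ descends to $T_{k_0}$.
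\end{proposition}
\begin{proof}
Let $A\subseteq\sO(W)$ be a finitely generated subalgebra with the same fraction field. The ring of regular functions on the generic fiber of $W\to\Spec(A)$ is this fraction field. The normalization of the generic fiber in $k(W)k_0$ is thus a $k_0$-variety with only constant regular functions. Replacing $k$ by $k_0$, we may assume that $\sO(W)=k$. This property is preserved when $W$ is replaced by its normalization in a finite extension of $k(W)$, and we make such replacements freely.

We claim that a finite \'etale covering $\cC\to W\times T$, whose generic fiber over $W$ is geometrically connected, has connected fibers at all closed points of $W$. The claim implies the proposition. Indeed, fix a closed point $w_0$ and consider the scheme of isomorphisms of torsors from $W\times\cV_{w_0}$ to $\cV$. We may assume that its connected components have geometrically connected generic fibers. One of them contains the identity section over $w_0\times T$. By the claim, it has degree $1$.

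To prove the claim, we may assume that $\cC\to W\times T$ is Galois. We may also assume that the normal compactification of its generic fiber is smooth and that the added points are $k(W)$-rational. Let $\ol T$ be the smooth compactification of $T$. Let $y$ be an added point, lying over $\infty\in\ol T-T$. Let $s\in k(T)$ be a local parameter at $\infty$ and $z$ a local parameter at $y$. We write
\begin{equation*}
s=uz^e+\cdots,\qquad ds/dz=cz^d+\cdots,\qquad\theta_y=u^{d+1}/c^e\in k(W)^\times,
\end{equation*}
where $u$ and $c$ are non-zero. The integers $e$ and $d$ depend only on $\infty$. The element $\theta_y^{-1}$ is the residue at $y$ of
\begin{equation*}
\eta=(ds)^{\otimes e}/s^{d+1}=(\theta_y^{-1}+\cdots)(dz/z)^{\otimes e}.
\end{equation*}

Let $v$ be a divisorial valuation of $k(W)$ with a center on $W$, and $\sO_v$ its valuation ring. Let $S$ be the normalization of $\ol T_{\sO_v}$ in $\cC_{\sO_v}$. The points above $\infty$ extend to sections of $S$, and we denote their sum by $B$. Since $\cC$ is \'etale over $W\times T$, the divisors of $s$ and $ds$ near $B$ are $eB$ and $dB$. So $\eta$ generates $\sO(e(K_S+B))$ near $B$. Applying \eqref{adj} to the section defined by $y$, with closed point $\beta$, we obtain
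\begin{equation}\label{theta}
v(\theta_y)=e\cdot\delta_\beta\geq0.
\end{equation}
As $W$ is normal, $\theta_y$ is a regular function on $W$. Hence it is a non-zero constant.

Now let $v$ be centered at a given closed point $w$. By \eqref{theta} and Lemma \ref{different}~(i), $S$ is regular along each of the added sections, and hence smooth over $\sO_v$ there. These sections cover $S-\cC_{\sO_v}$. So $S$ is smooth and proper over $\sO_v$. By Zariski's connectedness theorem, its special fiber is geometrically irreducible. Therefore $\cC_w$ is connected.
\end{proof}

\section{The factorization theorem}

\subsection{}{\it Proof of Theorem} \ref{main}.
Let $K_0$ be the field defined in \ref{Kzero}. By Proposition \ref{trdeg}, its transcendence degree is $\leq m$. Since it does not depend on the level, it suffices to show that the image of $\Delta(K_0)$ in each level $G$ centralizes $G^w$.

Let $(T,t_0,\cV)$ be as in Proposition \ref{family}. The section $t_0$ gives a decomposition
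\begin{equation*}
\pi_1(T_K)=\pi_1(T_{\ol K})\rtimes G_K.
\end{equation*}
The torsor $\cV$ defines a homomorphism $\wt\rho:\pi_1(T_K)\to G$ whose restriction to $G_K$ is induced by $\rho$. In particular $\wt\rho$ is surjective, so $N=\wt\rho(\pi_1(T_{\ol K}))$ is normal in $G$. Modulo $N$, the homomorphism $\wt\rho$ factors through $G_K$. Hence $\cV/N$ is isomorphic to $(V/N)\times T$ over $T_K$, and then over $U\times T$ by normality. By Proposition \ref{family}~(ii), we have
\begin{equation}\label{contain}
G^w\subseteq N.
\end{equation}

By Proposition \ref{family}~(i) and Proposition \ref{moduli}, the restriction of $\wt\rho$ to $\pi_1(T_{\ol K})$ factors through $\pi_1(T_{\ol K_0})$. An element $\sigma\in\Delta(K_0)$ acts trivially on $\ol K_0$. So, for every $\gamma\in\pi_1(T_{\ol K})$, the elements $\sigma\gamma\sigma^{-1}$ and $\gamma$ have the same image in $\pi_1(T_{\ol K_0})$. Hence $\wt\rho(\sigma)$ centralizes $N$. We conclude by \eqref{contain}.\hfill$\Box$

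\subsection{}{\it Proof of Corollary} \ref{simple}.
In case (2), we have $\Gamma^w=\Gamma$, and its centralizer is trivial. In case (1), $\Gamma^w$ is Zariski dense in $\mathbf G$, so its centralizer is again trivial. It remains to bound $m$ in this case. A finite $p$-subgroup of $\mathbf G$ normalizes a maximal torus (\cite{bs}). The Weyl group permutes faithfully the weights of the given representation, and there are at most $r<p$ of them. So its order is prime to $p$. Hence each $P_x$ lies in a maximal torus, and $m\leq\mathrm{rank}\,\mathbf G$.\hfill$\Box$

\begin{remark}
The bound $m$ in Theorem \ref{main} is attained. Let $p>3m$, and let $\sF$ be the direct sum of the pull-backs, by the $m$ projections of $\mathbb G_{\mathrm m}^m\subseteq(\bP^1)^m$, of the adjoint sheaf of the rank $2$ Kloosterman sheaf. The assumptions hold, and $\Gamma^w$ is Zariski dense in $\mathrm{PGL}_2^m$. If a coordinate $x_i$ is transcendental over $K_0$, then $\Delta(K_0)$ has open image in $G_{k(x_i)}$, so $\rho$ is non-trivial on it. Hence $K_0=K$.
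\end{remark}

\section{Cyclic wild monodromy}

\subsection{}\label{cycset}
In this section, we take the assumptions of Theorem \ref{cyclic}. We may assume that $R\neq0$. All subgroups of order $p$ of $\Gamma$ are conjugate. By \ref{generic}, the wild inertia groups at the generic points of $D$ have order $1$ or $p$. So $\Gamma^w$ is generated by the subgroups of order $p$.

We shall use the following criterion. Suppose that the image $I$ of $I_x$ in a level has a normal subgroup $P$ of order $p$. Then $P$ is its only subgroup of order $p$. Hence the $I/P$-covering of $U_x$ is tame, and $P$ is a $p$-Sylow subgroup of $I$ by Abhyankar's lemma.

\begin{lemma}\label{nef}
Assume that $n=2$. Let $G$ be a level and $E$ a component of the support of $R$. Then $R\cdot E\geq0$. If $R\cdot E=0$, the irreducible components of $\pi^{-1}(E)$ are pairwise disjoint. These assertions do not require the bound on $R^2$.
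\end{lemma}
\begin{proof}
Put $b=r-\dim M^P$, where $P\subseteq G$ has order $p$. By \ref{generic}, along a component of $R$ the covering is given over a tame extension $L_e$ by an Artin--Schreier equation with a pole of order $s$ prime to $p$. So its residue extension is separable, its Swan conductor is $bs/e$, and its logarithmic different has valuation $(1-1/p)s/e$ with respect to $L$. Putting $B=\pi^{-1}(D)_{\mathrm{red}}$ and $c=(1-1/p)/b$, we get
\begin{equation}\label{canonical}
K_Y+B=\pi^*(K_X+D+cR).
\end{equation}

Let $\wt E$ be a component of $\pi^{-1}(E)$, and $g$ the genus of $\wt E^\nu$. Let $\Sigma\subseteq\wt E^\nu$ be the inverse image of the singular locus of $D$. Since $\wt E^\nu\to E$ is separable, the Hurwitz formula gives
\begin{equation*}
\pi^*(K_X+D)\cdot\wt E\leq2g-2+\#\Sigma.
\end{equation*}
With \eqref{adj} and \eqref{canonical}, we obtain
\begin{equation*}
c\cdot\deg(\wt E/E)\cdot(R\cdot E)\geq\sum_\beta\delta_\beta-\#\Sigma.
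\end{equation*}
Through the image of a point of $\Sigma$ there passes a component of $B$ which does not lie over $E$. By Lemma \ref{different}, the right-hand side is non-negative, and it is positive if $\wt E$ meets another component of $\pi^{-1}(E)$.
\end{proof}

\begin{proposition}\label{blowup}
Assume that $n=2$. Blow up successively the points where {\rm(NpS)} fails. This process stops after at most $R^2$ steps, and all coefficients of the Swan divisor on the resulting surface are less than $p$.
\end{proposition}
\begin{proof}
Let $X_i$ be the surface obtained after $i$ steps, $R_i$ the Swan divisor on it and $R^*$ the pull-back of $R$. We assume by induction that the coefficients of $R_i$ are less than $p$. Then $R_i$ is nef by Lemma \ref{nef}. By the projection formula, $R^*\cdot R_i=R^2$.

Suppose that (NpS) fails at $x\in X_i$, and fix a level $G$ at which it fails. Let $Y_i$ be the normalization of $X_i$ in $V$, $y$ a point of $Y_i$ above $x$, and $I$ its stabilizer. By Abhyankar's lemma, $x$ lies in the support of $R_i$.

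We claim that $R_i\cdot E\geq1$ for every boundary component $E$ through $x$. This is clear if $E$ is not a component of $R_i$. If $E$ is a component of $R_i$ and $R_i\cdot E=0$, then only one component above $E$ passes through $y$, by Lemma \ref{nef}. Its wild inertia group is then normal in $I$, which contradicts \ref{cycset}. The claim gives
\begin{equation*}
\mathrm{mult}_x(R^*)=\sum_{E\ni x}\ord_E(R^*)\leq R^*\cdot R_i=R^2<p.
\end{equation*}
Let $h:X_{i+1}\to X_i$ be the blow-up of $x$ and $F$ its exceptional curve. By Theorem \ref{hu}, the coefficient of $F$ in $R_{i+1}$ is at most $\mathrm{mult}_x(R^*)$. So the induction hypothesis holds on $X_{i+1}$.

Write $R_{i+1}=h^*R_i-aF$, where $a=R_{i+1}\cdot F$ is a non-negative integer. Suppose that $a=0$. Then $F$ is a component of $R_{i+1}$, and the components of $Y_{i+1}$ above $F$ are disjoint by Lemma \ref{nef}. The fiber of $Y_{i+1}\to Y_i$ at $y$ is connected, so it is one of these components. Its wild inertia group is normal in $I$, which again contradicts \ref{cycset}. Hence $a\geq1$ and $0\leq R_{i+1}^2=R_i^2-a^2$.
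\end{proof}

\subsection{}\label{section}{\it Proof of Theorem} \ref{cyclic}.
For $n=2$, we apply Theorem \ref{main} to the surface given by Proposition \ref{blowup}. Assume that $n\geq3$. Let $B$ be the curve cut out by $n-1$ general members of $|H|$. It is smooth, connected and transversal to $D$. The Frattini subgroup of $\Gamma$ is open, so Bertini's theorem allows us to assume that $\pi_1(B\cap U)\to\Gamma$ is surjective.

These $n-1$ members define a rational map $X\dashrightarrow\bP^{n-2}$, and the closures of its fibers are surfaces containing $B$. Let $\Omega$ be an algebraic closure of $k_1=k(\bP^{n-2})$ and $S$ the geometric generic surface. It is smooth and transversal to $D$, it contains $B_\Omega$, and $\Omega(S)=K\otimes_{k_1}\Omega$. The monodromy group of $\sF|_S$ is $\Gamma$. By \ref{generic} and Theorem \ref{hu}, we have
\begin{equation*}
\SW_S(\sF)\leq R|_S\qquad\text{and}\qquad R|_B=\SW_B(\sF)\leq\SW_S(\sF)|_B.
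\end{equation*}
Since $B_\Omega$ is ample on $S$, we get $\SW_S(\sF)=R|_S$. So the case $n=2$ applies to $S$, with the same group $\Gamma^w$ (\ref{cycset}).

Let $K_S\subseteq\Omega(S)$ be the resulting field (\ref{Kzero}). Its construction involves no choice, so it is stable under $\Aut(\Omega/k_1)$. Let $\Gamma'$ be the centralizer of $\Gamma^w$ in $\Gamma$. The homomorphism $G_{\Omega(S)}\to\Gamma/\Gamma'$ factors through $G_{K_S}$.

The group $\Gamma'$ has order prime to $p$, since otherwise the center of $\Gamma^w$ would contain a non-trivial normal $p$-subgroup of $\Gamma$. Let $P\subseteq\Gamma$ have order $p$. If the $p$-Sylow subgroup of $\Gamma/\Gamma'$ were normal, then $P\Gamma'=P\times\Gamma'$ would be normal in $\Gamma$, and so would $P$. Hence every sufficiently large finite quotient $Q$ of $\Gamma/\Gamma'$ has a non-normal $p$-Sylow subgroup. In particular, $K_S$ has transcendence degree $1$ over $\Omega$.

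Fix such a quotient $Q$. Let $\wt K/K$ be the corresponding extension, $\wt B\to B$ the corresponding connected covering of smooth projective curves, and $\wt C$ the smooth projective curve of the corresponding extension of $K_S$. The rational map to $\wt C$ from the $Q$-covering of $S$ is defined in codimension $1$. So it induces a $Q$-equivariant morphism
\begin{equation*}
\phi:\wt B_\Omega\to\wt C.
\end{equation*}
Stabilizers of points of $\wt C$ have normal $p$-Sylow subgroups, so $Q$ has no fixed point on $\wt C$. Hence $\phi$ is not constant, and restriction to $\wt B_\Omega$ embeds $\Omega(\wt C)$ in $\Omega(\wt B)$.

We claim that some non-constant $k$-morphism from $\wt B$ to a $k$-variety factors through $\phi$ over $\Omega$. Suppose that $\wt C$ has positive genus. The reduced neutral component $J_0$ of the kernel of $\mathrm{Jac}(\wt B)_\Omega\to\mathrm{Jac}(\wt C)$ is defined over $k$, by Chow's theorem (\cite[\S3]{conrad}). A multiple of an Albanese map $\wt B\to\mathrm{Jac}(\wt B)/J_0$ has the required property. Suppose that $\wt C$ has genus $0$. By \ref{Kzero}, $K_S$ contains a non-constant function which is regular outside $D$. Let $c\in\wt C$ be a pole of it, and $c'\neq c$ a conjugate of $c$ under $Q$. The divisor $\phi^*(c-c')$ is principal and supported above $B\cap D$. So it is the divisor of an element of $k(\wt B)$. This proves the claim.

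By the claim, a fiber of $\phi$ which contains a $k$-point consists of $k$-points. Choose $b\in\wt B(k)$ such that $\phi(b)$ has trivial stabilizer. Choose $f\in k(\wt B)$ with a zero at $b$ and with no zero or pole at the other points of $\phi^{-1}(Q\cdot\phi(b))$. Its norm $g\in\Omega(\wt C)$ has trivial stabilizer in $Q$, and the divisor of $\phi^*g$ is defined over $k$. After multiplying $g$ by a constant, we have $\phi^*g\in k(\wt B)$.

The field $\Omega(\wt C)$ is the algebraic closure of $K_S$ in $\wt K\otimes_{k_1}\Omega$, so it is stable under $\Aut(\Omega/k_1)$. All conjugates of $g$ under this group have the same restriction to $\wt B_\Omega$, hence they are equal. After replacing $g$ by $g^{p^a}$ for some $a$, we thus have $g\in\wt K$. Then $\wt K=K(g)$, and the coefficients of the minimal polynomial of $g$ lie in the field
\begin{equation*}
K_1=\{u\in K\cap K_S\,;\,u|_{B_\Omega}\in k(B)\}.
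\end{equation*}
This field embeds in $k(B)$ and does not depend on $Q$. Let $K_0$ be its algebraic closure in $K$. Then $\Delta(K_0)$ has trivial image in every $Q$, that is, $\rho(\Delta(K_0))\subseteq\Gamma'$.\hfill$\Box$

\subsection{}{\it Proof of Corollary} \ref{ranktwo}.
(1) The sheaf $\End(\sF)$ has rank $4<p$. Its monodromy group is the image $\ol\Gamma$ of $\Gamma$ in $\mathrm{PGL}_2$, which is not solvable. A non-trivial subgroup of a torus of $\mathrm{PGL}_2$ has exactly two fixed points on $\bP^1$, so it cannot be normal in $\ol\Gamma$. A $p$-subgroup of $\ol\Gamma$ is cyclic and lies in a torus, and the centralizer of an element of order $p$ lies in a torus. Hence $\ol\Gamma$ has no non-trivial normal $p$-subgroup, and the centralizer of $\ol\Gamma{}^w$ is trivial. We conclude by Theorem \ref{cyclic}.

(2) After shrinking $U$ and enlarging the finite field, the field $K_0$ is given by a morphism $f:U\to C$ to a curve, defined over the finite field. The kernel $\Delta(K_0)$ is the same for the arithmetic and the geometric Galois groups. So the arithmetic projective representation factors through the Galois group of the function field of $C$.

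Choose a smooth curve $C'\subseteq U$ which dominates $C$. On a dense open subset of a reduced component of $U\times_CC'$ which dominates $U$, the pull-backs of $\sF$ and of $\sF|_{C'}$ differ by a twist of rank $1$. This twist has finite order, because the determinants do. The irreducible sheaf $\sF|_{C'}$ is of geometric origin by the work of Drinfeld and Lafforgue (\cite{laf}). Hence so is the pull-back of $\sF$ by a generically finite map. On a dense open subset, $\sF$ is a direct summand of the direct image of this pull-back.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{as1} A. Abbes and T. Saito, {\it Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002), 879--920.

\bibitem{mla} A. Abbes and T. Saito, {\it Analyse micro-locale $\ell$-adique en caract\'eristique $p>0$: le cas d'un trait}, Publ. Res. Inst. Math. Sci. 45 (2009), 25--74.

\bibitem{rc} A. Abbes and T. Saito, {\it Ramification and cleanliness}, Tohoku Math. J. 63 (2011), 775--853.

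\bibitem{bm} J. Bertin and A. M\'ezard, {\it D\'eformations formelles des rev\^etements sauvagement ramifi\'es de courbes alg\'ebriques}, Invent. Math. 141 (2000), 195--238.

\bibitem{bs} A. Borel and J.-P. Serre, {\it Sur certains sous-groupes des groupes de Lie compacts}, Comment. Math. Helv. 27 (1953), 128--139.

\bibitem{conrad} B. Conrad, {\it Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006), 37--108.

\bibitem{cs} K. Corlette and C. Simpson, {\it On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

\bibitem{dr} V. Drinfeld, {\it On a conjecture of Deligne}, Mosc. Math. J. 12 (2012), 515--542.

\bibitem{har} D. Harbater, {\it Moduli of $p$-covers of curves}, Comm. Algebra 8 (1980), 1095--1122.

\bibitem{hu} H. Hu, {\it Logarithmic ramifications of \'etale sheaves by restricting to curves}, arXiv preprint (2017); Int. Math. Res. Not. (2019).

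\bibitem{kato} K. Kato, {\it Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. 83 (1989), 101--131.

\bibitem{katz} L. Katzarkov, {\it Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.

\bibitem{ked} K. S. Kedlaya, {\it Good formal structures for flat meromorphic connections, I: surfaces}, Duke Math. J. 154 (2010), 343--418.

\bibitem{kollar} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Tracts in Math. 200, Cambridge Univ. Press, 2013.

\bibitem{laf} L. Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002), 1--241.

\bibitem{lau} G. Laumon, {\it Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981), 173--219.

\bibitem{lpt} F. Loray, J. V. Pereira and F. Touzet, {\it Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016), 263--308.

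\bibitem{pries} R. Pries, {\it Equiramified deformations of covers in positive characteristic}, arXiv:math/0403056.

\bibitem{xiao} L. Xiao, {\it On ramification filtrations and $p$-adic differential modules, I: the equal characteristic case}, Algebra Number Theory 4 (2010), 969--1027.

\bibitem{zuo} K. Zuo, {\it Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds}, Invent. Math. 118 (1994), 37--46.

\end{thebibliography}

\end{document}
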